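\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Supp}{Supp}

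\begin{document}

\title[Extension of jets from lc centres]{On the extension of jets from
log-canonical centres and Fujita's very ampleness conjecture in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14C20 (primary), 14F18, 32J25 (secondary)}

\begin{abstract}
Let $L$ be an ample line bundle on a projective manifold $X$ of dimension
$n\geq3$. By extending jets from log-canonical (lc) centres attached to higher
jumping numbers, it is shown that $|K_X+mL|$ with $m\geq4n^3$ is an embedding
outside a subset of codimension at least $3$, hence outside finitely many points
on a threefold. A bound depending only on the dimension and the order is obtained
for jets of any order, also in the presence of the multiplier ideal sheaf of an
arbitrary plurisubharmonic potential. An explicit example shows that codimension
$3$ is optimal in this generality. One ingredient is a uniform lower bound for
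Seshadri constants outside a subset of codimension $2$, which is again the optimal
codimension.
\end{abstract}

\maketitle

\section{Introduction and preparation}

\subsection{Background and main results}

In \cite{Chan}, Chan studies the extension of adjoint sections from the lc centres
of $(X,\varphi_L,\psi)$, which lie in the support of the quotient
$\I(\varphi_L)/\I(\varphi_L+\psi)$ of multiplier ideal sheaves. As in
\cite{Dem-ext}, the ideal $\I(\varphi_L)$ may be non-trivial, so that these centres
may belong to higher jumping numbers. The application in view there is the dlt
extension conjecture of \cite{DHP}. A dlt extension theorem has recently been
proved by Cao and P\u aun \cite{CP}, following the manuscripts of OpenAI on
abundance (see \cite{OAI}). This paper turns to the other classical purpose of
extension from lc centres.

\begin{conjecture}[Fujita \cite{Fujita}]\label{conj:Fujita}
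If $L$ is an ample line bundle on a projective manifold $X$ of dimension $n$, then
$K_X+mL$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$.
\end{conjecture}

For global generation, bounds depending only on $n$ go back to Angehrn and Siu
\cite{AS}; see also \cite{Helmke}, \cite{Kawamata} and the linear bound in
\cite{Han}. Much less is known on very ampleness beyond Reider's theorem for
surfaces \cite{Reider}. With $m$ depending only on $n$, the bundle $2K_X+mL$ is
very ample (\cite{Siu}, \cite{Dem-va}), while $K_X+mL$ separates points
(\cite{AS}) and separates tangent vectors outside some proper subvariety
(\cite{EKL}). To the author's knowledge, for $n\geq3$, it has not even been
excluded that tangent vectors fail to be separated along a divisor for arbitrarily
large $m$.

The difficulty is that, in order to prescribe a derivative, one has to go beyond
the first jumping number. Neither Helmke's bound on the multiplicity of an lc
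centre nor the specialisation argument of Angehrn and Siu applies to the centres
which then appear.

\begin{definition}
Let $M$ be a line bundle and $\I$ an ideal sheaf on $X$. The sheaf $M\otimes\I$ is
said to \emph{generate its $s$-jets at $x$} if, for every germ
$f\in(M\otimes\I)_x$, there is a global section of $M\otimes\I$ congruent to $f$
modulo $\m_x^{s+1}M$. For $\I=\OO_X$ this is the usual notion.
\end{definition}

For $d\geq2$, $t>0$ and $n\geq3$, set
\[
\alpha_d:=\frac{(d+1)^{1/d}-1}{2d}\geq\frac{\log(d+1)}{2d^2}
\qquad\text{and}\qquad
\kappa_n(t):=n+\frac{t^n}{n(n-1)^{n-1}}\;.
\]

\begin{thm}[ref.~Section \ref{sec:proofs}]\label{thm:Fujita}
Let $L$ be an ample and $P$ a nef line bundle on a projective manifold $X$ of
dimension $n\geq3$. If $s\geq0$ and
\[
m>m_0(n,s):=\frac{\kappa_n(n+s)}{\alpha_n}+(n-2)(n+s)\;,
\]
then $K_X+mL+P$ generates $s$-jets outside a Zariski closed subset of codimension
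at least $3$.

In particular, for $m\geq4n^3$, the system $|K_X+mL|$ defines an injective
morphism which is an embedding outside a closed subset of codimension at least
$3$. On a threefold, $|K_X+mL|$ is an embedding outside finitely many points for
all $m\geq90$.
\end{thm}

When a plurisubharmonic (psh) potential is allowed, the answer is complete as far
as the codimension is concerned.

\begin{thm}[ref.~Section \ref{sec:proofs} and Example \ref{ex:main}]\label{thm:twisted}
Let $X$ and $L$ be as above, and let $F$ be a line bundle with a psh potential
$\varphi$ having arbitrary singularities. If
\[
m>m_0'(n,s):=\frac{\kappa_n(2n+2s)}{2\alpha_n}+\frac{2(n+s)^2}{\alpha_{n-1}}\;,
\]
then $(K_X+F+mL)\otimes\I(\varphi)$ generates its $s$-jets outside a Zariski closed
subset of codimension at least $3$. Conversely, for all $n\geq3$ and $m\geq1$,
there are such data for which the $1$-jets fail to be generated along a subvariety
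of codimension exactly $3$.
\end{thm}

Two further results enter the proofs. The first concerns the Seshadri constants
$\eps(L,x)$. Ein, K\"uchle and Lazarsfeld \cite{EKL} bound them from below at very
general points, and Miranda's examples \cite[\S5.2]{Laz} show that they can be
arbitrarily small along a subvariety of codimension $2$. The remaining codimension
is settled as follows (for smooth surfaces, see \cite{EL}).

\begin{thm}[ref.~Section \ref{sec:Seshadri}]\label{thm:Seshadri}
Let $L$ be an ample line bundle on an irreducible projective variety $W$ of
dimension $d\geq2$, and let $Y\subset W$ be an irreducible subvariety of
codimension $1$. Then, for very general $y\in Y$,
\[
\eps(L,y)\geq\frac{\alpha_d}{\mult_YW}\;.
\]
In particular, if $W$ is smooth and $\beta<\alpha_d$, the closed set
$\{x\mid\eps(L,x)\leq\beta\}$ has codimension at least $2$.
\end{thm}

By Miranda's examples, Theorem \ref{thm:Fujita} cannot follow in codimension $2$
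from a bound on $\eps(L,x)$. The second result gets around this. It is an
extension theorem for the lc locus in the sense of \cite{Chan}, with any number of
jumps allowed, and it needs local positivity \emph{only along that locus}. Here
$\J(\cdot)$ denotes the multiplier ideal sheaf of a $\Q$-divisor.

\begin{thm}[ref.~Section \ref{sec:extension}]\label{thm:extension}
Let $\Delta$ and $D$ be effective $\Q$-divisors on a projective manifold $X$ of
dimension $n$, and let $S$ be the support of $\J(\Delta)/\J(\Delta+D)$. Let $N$ be
a line bundle and $H$ an ample $\Q$-divisor such that $N-\Delta-H$ and
$N-\Delta-D-H$ are nef. Suppose that $x\in X$ satisfies
\[
\eps(H|_S,x)>n+s\;.
\]
Then every germ of $(K_X+N)\otimes\J(\Delta)$ at $x$ is congruent to a global
section of this sheaf modulo $\J(\Delta+D)_x+\m_x^{s+1}$.
\end{thm}

The two are linked by Proposition \ref{prop:location}. It says that the
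positive-dimensional lc centres of a general divisor with high multiplicity at $x$
consist of points with small Seshadri constant. They therefore lie in a fixed set
of codimension $2$, whatever $x$ is. The proof of Theorem \ref{thm:Seshadri} uses
the differentiation argument of \cite{EKL}, in the form used by Nakamaye
\cite{Nakamaye}. The new point is to follow it by a count of jets at a
\emph{different} point of the moving curve. The proof of Theorem
\ref{thm:extension} uses the Kawamata--Shokurov perturbation method.

Conjecture \ref{conj:Fujita} itself is not proved here. The constants are not the
conjectured ones, and the exceptional set in Theorem \ref{thm:Fujita} is not shown
to be empty. No claim is made on the $L^2$ estimates conjectured in \cite{Chan}.

\subsection{Notation}

\begin{notation}
All varieties are defined over $\C$. Line bundles are written additively, and
$\equiv$ denotes numerical equivalence. A property holds at a \emph{very general}
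point if it holds outside countably many proper subvarieties.
\end{notation}

\begin{notation}
For an ample $\Q$-divisor $A$ on a projective variety $W$ and a closed subset
$S\subset W$, set
\[
\eps(A|_S,x):=\inf_C\frac{A\cdot C}{\mult_xC}\;,
\]
where $C$ runs over the irreducible curves with $x\in C\subset S$. The infimum is
$+\infty$ if there is no such curve. Write $\eps(A,x)$ when $S=W$.
\end{notation}

\begin{notation}
For a psh potential $\varphi$, the ideal $\I(\varphi)$ consists of the germs $f$
such that $|f|^2e^{-\varphi}$ is locally integrable. A $\Q$-divisor is \emph{klt}
at a point if its multiplier ideal is trivial there.
\end{notation}

\subsection{Basic setup}

Throughout, $X$ is a connected projective manifold of dimension $n$. The following
facts on an ample $\Q$-divisor $A$ on an irreducible projective variety $W$ are
used.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $z$ is a smooth point of $W$ and $0<\rho<\eps(A,z)$, then
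$H^0(W,kA)\to\OO_{W,z}/\m_z^{\lceil k\rho\rceil}$ is surjective for all large and
divisible $k$ (\cite[Thm.~5.1.17]{Laz}).
\item\label{S2} If $W$ is smooth, then $\{z\mid\eps(A,z)>\beta\}$ is Zariski open
for every $\beta$, as ampleness is open in the family of one-point blow-ups.
\item\label{S3} If $A$ is a line bundle and $\dim W\geq1$, then
$\eps(A,z)\geq1/\dim W$ for very general $z\in W$ (\cite[Thm.~1]{EKL}).
\end{enumerate}
The vanishing theorems of Kawamata--Viehweg (absolute and relative) and Nadel, the
restriction theorem and asymptotic multiplier ideals are used as in
\cite[Ch.~9 and 11]{Laz}. Recall in particular the following.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} One has $\J(\m_x^{n+s})=\m_x^{s+1}$. If $\mult_xD\geq n+s$, then
$\J(D)\subset\m_x^{s+1}$.
\item\label{M2} If $B$ is a general member of a linear system with base ideal $\fb$
and $0<c<1$, then $\J(cB)=\J(\fb^c)$.
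\end{enumerate}

\subsection{Technical preparation}

The first lemma is a truncated form of an inequality of de Fernex, Ein and
Musta\c t\u a \cite{dFEM}, and its proof follows theirs.

\begin{lemma}\label{lem:colength}
Let $\n$ be the maximal ideal of $\OO=\OO_{\C^r,0}$ and $k$ a positive integer. If
an ideal $\fb\subset\OO$ satisfies $\lct(\fb)\leq1/k$, then
\[
\dim_\C\OO/\bigl(\fb+\n^{k(r+1)}\bigr)\geq\frac{(kr)^r}{r!}\;.
\]
\end{lemma}

\begin{proof}
Assume $\fb\neq0$, the other case being clear. Order the monomials by degree, and
lexicographically in each degree. Let $\fb_0$ be generated by the lowest monomials
of the elements of $\fb$. Then $\fb+\n^p$ and $\fb_0+\n^p$ have the same colength
for every $p$.

Choose $f_1,\dots,f_q\in\fb$ whose lowest monomials generate $\fb_0$. A rescaling
of the coordinates with suitable positive weights degenerates each $f_i$ to its
lowest monomial. By semicontinuity of the lc threshold \cite{DK},
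\[
\lct(\fb_0)\leq\lct(f_1,\dots,f_q)\leq\lct(\fb)\leq1/k\;.
\]
By Howald's theorem \cite[Thm.~9.3.27]{Laz}, the point $e=(k,\dots,k)$ is not
interior to the Newton polyhedron of $\fb_0$. So there is a non-zero
$w\in\mathbb R_{\geq0}^r$ such that $w\cdot\gamma\geq w\cdot e$ whenever
$z^\gamma\in\fb_0$. The colength in question is thus at least the number of
lattice points in
\[
\{\gamma\in\mathbb R^r_{\geq0}\mid|\gamma|<k(r+1),\ w\cdot\gamma<w\cdot e\}\;.
\]
This number is at least the volume of the set, since the set is stable under
rounding down. The simplex $\{\gamma\geq0,\ |\gamma|\leq k(r+1)\}$ has centroid
$e$. By Gr\"unbaum's inequality \cite{Grunbaum}, a half-space whose boundary
contains the centroid of a convex body contains at least the fraction
$(r/(r+1))^r$ of its volume. This gives the claim.
\end{proof}

The second lemma is the usual passage from potentials to divisors.

\begin{lemma}\label{lem:psh}
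Let $\varphi$ be a psh potential on a line bundle $F$, let $L$ be ample and let
$\eta>0$ be rational. There is an effective $\Q$-divisor $\Delta$ such that
$\J(\Delta)=\I(\varphi)$ and $F+\eta L-\Delta$ is ample.
\end{lemma}

\begin{proof}
There is a line bundle $B$ such that $(kF+B)\otimes\I(k\varphi)$ is globally
generated for all $k\geq1$. Moreover, local generators $g=(g_j)$ of $\I(k\varphi)$
satisfy $k\varphi\leq\log|g|^2+O(1)$ (see \cite{Dem-book} for both facts). The
latter inequality and H\"older's inequality give, respectively, the inclusions
\[
\I\bigl(\tfrac k{k-1}\varphi\bigr)\subset
\J\bigl(\I(k\varphi)^{\frac1{k-1}}\bigr)\subset\I(\varphi)\;.
\]
They are equalities for large $k$, by strong openness \cite{GZ} and the
compactness of $X$. In view of \ref{M2}, one can take for $\Delta$ the divisor of a
general section of $(kF+B)\otimes\I(k\varphi)$ divided by $k-1$, with $k$ large.
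\end{proof}

\section{Seshadri constants and the location of lc centres}

\subsection{Seshadri constants along a divisor}\label{sec:Seshadri}

\begin{proof}[Proof of Theorem \ref{thm:Seshadri}]
Set $\mu:=\mult_YW$ and suppose that the first claim fails. Pointed irreducible
curves in $W$ are parametrised by countably many varieties. Hence there are a
rational number $\beta<\alpha_d/\mu$, a smooth irreducible variety $T$, a dominant
morphism $g\colon T\to Y$ and an irreducible family $\mathcal C\subset W\times T$
of irreducible curves $C_t\ni g(t)$ such that
\begin{equation}\label{eq:small}
L\cdot C_t<\beta\mult_{g(t)}C_t\qquad\text{for all }t\in T\;.
\end{equation}
Since $\beta<1/(d-1)$, it follows from \ref{S3} applied to $Y$ that not all $C_t$
lie in $Y$. The closure of the image of $\mathcal C$ in $W$ is therefore
irreducible and strictly contains $Y$. So \emph{$\mathcal C\to W$ is dominant}.

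Fix a very general point $(z,t_0)\in\mathcal C$, and write $y:=g(t_0)$ and
$C:=C_{t_0}$. Then $W$ and $C$ are smooth at $z$, the variety $\mathcal C$ is smooth
at $(z,t_0)$, and $\mathcal C\to W$ is a submersion there. Moreover,
$\mult_yW=\mu$, and $\eps(L,z)\geq1/d$ by \ref{S3}.

\smallskip\noindent\emph{Step 1. If $k,i\geq1$ and $j:=i+\lceil k\beta\rceil$, then
every $f\in H^0(W,kL\otimes\m_y^j)$ lies in $\I_C^{\,i}$ at $z$.}

Let $\mathcal K\subset\OO_{W\times T}$ be the ideal of the graph of $g$. As $t_0$ is
very general, generic flatness and base change apply at $t_0$ for all $k$ and $j$.
They show that $f$ extends to a section $\tilde f$ of $kL\otimes\mathcal K^j$ over
$W\times T'$, where $T'$ is a coordinate neighbourhood of $t_0$.

The coordinate vector fields of $T'$ act as derivations. So, for
$|\gamma|\leq i$, the derivative $\partial_t^\gamma\tilde f$ is a section of
$kL\otimes\mathcal K^{\lceil k\beta\rceil}$. Its restriction to $W\times\{t\}$ lies
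in $\m_{g(t)}^{\lceil k\beta\rceil}$, and hence vanishes on $C_t$ by
\eqref{eq:small}. Thus all these derivatives vanish on $\mathcal C$.

Since $\mathcal C\to W$ is a submersion at $(z,t_0)$, there is a linear subspace
$U$ of the $t$-coordinate space which is complementary to the tangent space of
$\mathcal C$. The map $\mathcal C\times U\to W\times T'$ given by translation in $t$
is biholomorphic near $((z,t_0),0)$. Taylor expansion along $U$ shows that
$\tilde f$ vanishes to order greater than $i$ along $\mathcal C$ near $(z,t_0)$.
Restricting to $t=t_0$ completes this step.

\smallskip\noindent\emph{Step 2. Counting conditions at $y$ and at $z$.}

Take a rational number $\rho\in(0,1/d)$ and set $a:=\rho/(2\mu)$. Let $k$ be large
and divisible, and apply Step 1 with $i=ka$. By \ref{S1}, the map
\[
H^0(W,kL)\to\OO_{W,z}/(\I_C^{ka}+\m_z^{k\rho})
\]
is surjective, and by Step 1 it kills $H^0(W,kL\otimes\m_y^{k(a+\beta)})$. Therefore
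\[
\dim\OO_{W,z}/(\I_C^{ka}+\m_z^{k\rho})\leq\dim\OO_{W,y}/\m_y^{k(a+\beta)}\;.
\]
The left-hand side is computed by counting monomials in coordinates in which $C$ is
an axis. Multiplying by $d!/k^d$ and letting $k\to\infty$, one obtains
\[
d\rho\,a^{d-1}-(d-1)a^d\leq\mu\,(a+\beta)^d\;.
\]
Here the left-hand side equals $(2\mu d-d+1)a^d$, which is at least
$\mu(d+1)a^d$. Hence $\beta\geq a\bigl((d+1)^{1/d}-1\bigr)$. Letting $\rho\to1/d$
gives $\beta\geq\alpha_d/\mu$, a contradiction.

The last claim follows, as the set in question is closed by \ref{S2} and contains
no divisor.
\end{proof}

\subsection{Lc centres of a general divisor with high multiplicity}

\begin{prop}\label{prop:location}
Let $n\geq2$. Let $A$ be an ample $\Q$-divisor on $X$ and $t>0$ a rational number
with $A^n>t^n$. For every $x\in X$, there is an effective $\Q$-divisor $D\equiv A$
with $\mult_xD\geq t$ such that every positive-dimensional irreducible component
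of the zero locus of $\J(D)$ is contained in
\[
\{z\in X\mid\eps(A,z)\leq\kappa_n(t)\}\;.
\]
\end{prop}

\begin{proof}
For divisible $k$, let $\fb_k$ be the base ideal of
$V_k:=H^0(X,kA\otimes\m_x^{kt})$. It is non-zero for large $k$ since $A^n>t^n$. Let
$\J$ be the asymptotic multiplier ideal of this graded sequence, so that
$\J(\fb_k^{1/k})=\J$ for all large and divisible $k$. Fix one such $k\geq2$, and
let $D$ be the divisor of a general element of $V_k$ divided by $k$. Then
$\J(D)=\J$ by \ref{M2}, and $\mult_xD\geq t$.

Suppose that a positive-dimensional component $Z$ of the zero locus of $\J$ is not
contained in the given set. By \ref{S2}, there are a smooth point $z\in Z$ and a
rational number $\rho$ with $\kappa_n(t)<\rho<\eps(A,z)$. Choose coordinates
$(z',\tau)\in\C^{n-1}\times\C$ centred at $z$ such that the $\tau$-axis lies in $Z$.
For large and divisible $k$, consider the finite $\C\{\tau\}$-module
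\[
\mathcal N:=\OO_{X,z}/\bigl(\fb_k+(z')^{kn}\bigr)\;.
\]
Its rank is the colength of $\fb_k+(z')^{kn}$ restricted to a general slice
$\{\tau=\tau_0\}$, taken at the point $(0,\tau_0)$. This point lies in $Z$. By the
restriction theorem, the restriction of $\fb_k$ to the slice has lc threshold at
most $1/k$ there. Lemma \ref{lem:colength} with $r=n-1$ bounds the rank from below,
and so
\[
\dim\mathcal N/\tau^{k(\rho-n)}\mathcal N
\geq k(\rho-n)\,\frac{k^{n-1}(n-1)^{n-1}}{(n-1)!}\;.
\]
Notice that $\m_z^{k\rho}\subset(z')^{kn}+(\tau^{k(\rho-n)})$. By \ref{S1}, the
space $H^0(X,kA)$ therefore surjects onto $\mathcal N/\tau^{k(\rho-n)}\mathcal N$.
The surjection kills $V_k$, whose codimension is at most $\binom{kt+n-1}{n}$.
Letting $k\to\infty$ yields
\[
n(\rho-n)(n-1)^{n-1}\leq t^n\;,
\]
which contradicts $\rho>\kappa_n(t)$.
\end{proof}

\section{Effective extension of jets}

\subsection{Extension from the lc locus}\label{sec:extension}

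\begin{proof}[Proof of Theorem \ref{thm:extension}]
Write $M:=K_X+N$. Let $\pi\colon\widetilde X\to X$ be a log-resolution of $\Delta$,
$D$ and $\m_x$ obtained by blowing up smooth centres, and write
$\m_x\OO_{\widetilde X}=\OO(-E)$. Choose a rational number $\delta\in(0,1)$ such that
\begin{equation}\label{eq:delta}
(1-\delta)\,\eps(H|_S,x)\geq n+s\;.
\end{equation}
Let $\sum G_i$ be an snc divisor containing the exceptional locus and the supports
of $\pi^*\Delta$, $\pi^*D$ and $E$. There is a $\Q$-divisor $R=\sum r_iG_i$ with
arbitrarily small $r_i>0$ such that $\delta\pi^*H-R$ is ample, and this condition
is open in the $r_i$. For $c\in[0,1]$, set
\[
\Theta_c:=\pi^*(\Delta+cD)+(n+s)E+R
\quad\text{and}\quad
\J_c:=\pi_*\OO\bigl(K_{\widetilde X/X}-\lfloor\Theta_c\rfloor\bigr)\;.
\]
Take $R$ small and general. Then it does not affect $\lfloor\Theta_0\rfloor$ and
$\lfloor\Theta_1\rfloor$, and $\lfloor\Theta_c\rfloor$ increases by only one prime
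divisor at a time as $c$ increases. In particular, $\J_0$ and $\J_1$ coincide with
$\J(\Delta)$ and $\J(\Delta+D)$ respectively on $X\setminus\{x\}$. Furthermore, by
\ref{M1},
\begin{equation}\label{eq:inclusions}
\J_0\subset\J(\Delta)\cap\m_x^{s+1}
\qquad\text{and}\qquad
\J_1\subset\J_0\cap\J(\Delta+D)\;.
\end{equation}

\smallskip\noindent\emph{Step 1. One has $H^1(X,M\otimes\J_0/\J_1)=0$.}

It suffices to treat each of the finitely many jumps of $\lfloor\Theta_c\rfloor$.
Let $c$ be one of them. For $c'$ slightly smaller than $c$, one has
$\lfloor\Theta_{c'}\rfloor=\lfloor\Theta_c\rfloor-G$ with $G$ one of the $G_i$, and
$G$ does not occur in the fractional part $\{\Theta_c\}$. Consider the line bundle
\[
\mathcal P:=\OO_G\bigl(K_{\widetilde X}+G+\pi^*N-\lfloor\Theta_c\rfloor\bigr)
\equiv K_G+\{\Theta_c\}|_G+(\pi^*N-\Theta_c)|_G\;.
\]
As $-\Theta_c$ is $\pi$-ample, the relative Kawamata--Viehweg theorem gives
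$R^1\pi_*\OO(K_{\widetilde X}-\lfloor\Theta_c\rfloor)=0$. Hence
\[
\pi_*\mathcal P=M\otimes\J_{c'}/\J_c\;.
\]
If this sheaf is zero, there is nothing to prove. Otherwise its support is all of
$\pi(G)$, because $\mathcal P$ is a line bundle on the irreducible variety $G$. It
is also a subquotient of $M\otimes\J_0/\J_1$, and so
\[
\pi(G)\subset S\cup\{x\}\;.
\]

It follows that $(1-\delta)\pi^*H-(n+s)E$ is nef on $G$. Indeed, a curve in $G$
which is contracted by $\pi$ has non-positive degree on $E$. Any other curve
$\gamma\subset G$ maps with some degree $e\geq1$ onto a curve $C\subset S$. Then
$\pi^*H\cdot\gamma=e\,H\cdot C$ and $E\cdot\gamma=e\mult_xC$, so \eqref{eq:delta}
applies. Now
\[
\pi^*N-\Theta_c=\pi^*(N-\Delta-cD-H)
+\bigl((1-\delta)\pi^*H-(n+s)E\bigr)+(\delta\pi^*H-R)
\]
is ample on $G$, the first summand being nef by assumption. Therefore
$H^1(G,\mathcal P)=0$ by the Kawamata--Viehweg theorem. As
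$H^1(X,\pi_*\mathcal P)$ injects into this group, the step is complete.

\smallskip\noindent\emph{Step 2. Extension of a germ.}

Let $f$ be a germ of $M\otimes\J(\Delta)$ at $x$. The sheaf $\J(\Delta)/\J_0$ is
supported at $x$, so $f$ defines a global section of $M\otimes\J(\Delta)/\J_0$. By
Step 1, this lifts to a global section of $M\otimes\J(\Delta)/\J_1$. Take its image
in $M\otimes\J(\Delta)/\J(\Delta+D)$. Since $N-\Delta-D$ is ample, Nadel's theorem
lifts the image to a global section of $M\otimes\J(\Delta)$. This section is
congruent to $f$ modulo $\J(\Delta+D)_x+(\J_0)_x$, and \eqref{eq:inclusions}
concludes the proof.
\end{proof}

\subsection{Generation of jets in codimension two}\label{sec:proofs}

For a line bundle $M$ and an ideal sheaf $\I$, the set of points at which
$M\otimes\I$ does not generate its $s$-jets is constructible. Indeed, it is the
set where two maps into the bundle of $s$-jets of $M$ have different ranks. One is
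given by the global sections of $M\otimes\I$, and the other locally by the products
of generators of $\I$ with monomials of degree at most $s$.

If the closure of this set had codimension at most $2$, the set would contain a
dense open subset of some irreducible subvariety of codimension $2$. \emph{It thus
suffices to fix an irreducible subvariety $Y\subset X$ of codimension $2$ and to
prove generation of jets at a very general point $y\in Y$.}

Notice also that $\kappa_n(t)>t$, since $t^n$ lies above its tangent line at
$t=n-1$, and that $\alpha_n<1$. So the volume condition in Proposition
\ref{prop:location} holds for $A=m_1L$ whenever $m_1>\kappa_n(t)/\alpha_n$.

\begin{proof}[Proof of Theorem \ref{thm:Fujita}]
Write $m=m_1+m_2$ with rational numbers $m_1>\kappa_n(n+s)/\alpha_n$ and
$m_2>(n-2)(n+s)$. By Theorem \ref{thm:Seshadri}, the closed set
\[
\Sigma:=\{z\in X\mid\eps(m_1L,z)\leq\kappa_n(n+s)\}
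\]
has codimension at least $2$. A very general point $y\in Y$ lies on no component of
$\Sigma$ other than possibly $Y$. It also satisfies $\eps(L|_Y,y)\geq1/(n-2)$ by
\ref{S3}.

Let $D\equiv m_1L$ be given by Proposition \ref{prop:location} for the point $y$ and
$t=n+s$, and let $S$ be the zero locus of $\J(D)$. Then $\J(D)\subset\m_y^{s+1}$ by
\ref{M1}. Every irreducible curve in $S$ passing through $y$ lies in $\Sigma$,
hence in $Y$. Therefore
\[
\eps(m_2L|_S,y)\geq\frac{m_2}{n-2}>n+s\;.
\]
Theorem \ref{thm:extension} with $\Delta=0$, $H=m_2L$ and $N=mL+P$ shows that
$K_X+mL+P$ generates $s$-jets at $y$.

For the remaining claims, direct evaluation gives $m_0(3,1)<90$ and
$m_0(4,1)<169$. For $n\geq5$, one has $\kappa_n(n+1)\leq n+\frac65e^2<n+9$, and so
\[
m_0(n,1)<\frac{2n^2(n+9)}{\log6}+n^2<4n^3\;.
\]
Finally, $K_X+mL$ is globally generated and separates points for
$m>\frac12n(n+3)$ by \cite{AS}.
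\end{proof}

\begin{proof}[Proof of the first claim of Theorem \ref{thm:twisted}]
Write $m=\eta+\frac12m_1+m_2$ with rational numbers $\eta>0$,
$m_1>\kappa_n(2n+2s)/\alpha_n$ and $m_2>2(n+s)^2/\alpha_{n-1}$. By Lemma
\ref{lem:psh}, there is an effective $\Q$-divisor $\Delta$ with
$\J(\Delta)=\I(\varphi)$ such that $F+\eta L-\Delta$ is ample. Let $W_1,\dots,W_p$
be the components of $\Delta$ with coefficient at least $\frac12$. By Theorem
\ref{thm:Seshadri}, the closed set
\[
\Sigma:=\{z\in X\mid\eps(m_1L,z)\leq\kappa_n(2n+2s)\}
\cup\operatorname{Sing}(\Supp\Delta)
\]
has codimension at least $2$.

Let $y\in Y$ be very general. If $\mult_y\Delta\geq n+s$, then
$\J(\Delta)\subset\m_y^{s+1}$ and there is nothing to prove. So assume that
$\mult_y\Delta<n+s$. Each $W_i$ passing through $y$ then contains $Y$ and satisfies
$\mult_YW_i<2(n+s)$. Apply Theorem \ref{thm:Seshadri} to these $W_i$ and \ref{S3} to
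$Y$. Since $y$ lies on no component of $\Sigma$ other than possibly $Y$, the set
$\Sigma':=\Sigma\cup W_1\cup\dots\cup W_p$ satisfies
\begin{equation}\label{eq:Sigma}
\eps(m_2L|_{\Sigma'},y)\geq\frac{m_2\,\alpha_{n-1}}{2(n+s)}>n+s\;.
\end{equation}

Proposition \ref{prop:location} with $t=2(n+s)$ provides an effective $\Q$-divisor
$D\equiv\frac12m_1L$ with $\mult_yD\geq n+s$ such that $2D$ is klt outside the union
of $\Sigma$ and a finite set. Outside $\Sigma'$, the divisor $2\Delta$ has smooth
support and coefficients less than $1$, so it is klt there. By the Cauchy--Schwarz
inequality, $\Delta+D$ is klt wherever both $2\Delta$ and $2D$ are. Thus every curve
in the support $S$ of $\J(\Delta)/\J(\Delta+D)$ lies in $\Sigma'$.

By \eqref{eq:Sigma}, Theorem \ref{thm:extension} applies at $y$ with $H=m_2L$ and
$N=F+mL$. As $\J(\Delta+D)\subset\J(D)\subset\m_y^{s+1}$, the claim follows.
\end{proof}

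\subsection{An explicit example}

The following example proves the second claim of Theorem \ref{thm:twisted}. The
construction of the polarisation follows the idea behind Miranda's examples.

\begin{example}\label{ex:main}
Fix $m\geq1$, and set $a:=m+2$ and $b:=a+1$. In $\C^3$ with coordinates $(x,y,u)$
and origin $o$, consider
\[
B_1:=\{u=x^b\}\;,\qquad B_2:=\{u=y^a\}\;,\qquad
\Gamma:=B_1\cap B_2=\{(\tau^a,\tau^b,\tau^{ab})\mid\tau\in\C\}\;.
\]
The surfaces $B_1$ and $B_2$ are smooth and meet transversally away from $o$.

\smallskip\noindent\emph{The threefold.}
Compactify $\C^3$ to the weighted projective space $\PP(1,a,b,ab)$. Let $X_0$ be a
projective resolution which is an isomorphism over the smooth locus $U$. Closures
and strict transforms are denoted by the same letters as the original sets.

The curve $\Gamma$ lies in $U$. It meets the divisor $G$ at infinity transversally
at a single point $\infty$, at which $1/\tau$ is a local coordinate on $\Gamma$. On
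$U$ one has
\[
K_{X_0}\sim-(1+a+b+ab)\,G\qquad\text{and}\qquad B_1\sim B_2\sim ab\,G\;.
\]

Choose a very ample divisor $A$ on $X_0$ such that $\I_\Gamma\otimes\OO(A)$ is
globally generated. For large $k$, the line bundle
$\OO_\Gamma(kA)\otimes\OO_\Gamma(-\infty)$ has a section whose divisor consists of
distinct points of $\Gamma\setminus\{o,\infty\}$. Let $\pi\colon X\to X_0$ be the
blow-up of these points, with exceptional divisor $E$, and set $L:=k\pi^*A-E$. Then
\[
L|_\Gamma\cong\OO_\Gamma(\infty)\;.
\]

The divisor $L$ is ample. Indeed, $\pi^*A-E$ has no base points outside $\Gamma$.
Take $\ell$ such that $\ell\pi^*A-E$ is ample. For small $\delta>0$, the divisor
\[
L-\delta(\ell\pi^*A-E)=\bigl(k-1-\delta(\ell-1)\bigr)\pi^*A+(1-\delta)(\pi^*A-E)
\]
has non-negative degree on every curve other than $\Gamma$. It has positive degree
on $\Gamma$ since $L\cdot\Gamma=1$. So it is nef, and $L$ is ample.

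\smallskip\noindent\emph{The potential.}
Let $B_0$ and $B_\infty$ be the divisors of zeros and poles of $u$ on $X$, and set
$Q:=\lfloor\frac1aB_\infty\rfloor+(B_\infty)_{\mathrm{red}}$. Near $\Gamma$ one has
$B_\infty=ab\,G$ and $Q=(b+1)G$. For a small rational number $\eta>0$, the
$\Q$-divisor
\[
\Delta:=(1-\eta)(B_1+B_2)+\bigl(\tfrac1a+\eta\bigr)(B_0-B_\infty)+Q
\]
is effective. Set $F:=B_1+B_2+Q+L$. Then $F-\Delta\equiv L+\eta(B_1+B_2)$ is ample
for small $\eta$. Hence $F$ carries a psh potential $\varphi$ with
$\I(\varphi)=\J(\Delta)$. The claim is that
\begin{equation}\label{eq:ideal}
u\in\J(\Delta)_o\subset(u,xy)\;.
\end{equation}

For the inclusion, consider the divisorial valuation centred on the $x$-axis which
is monomial with weights $(1,a)$ in $(y,u)$. It has log discrepancy $a+1$, and its
value on $\Delta$ is $a(1+\frac1a)=a+1$. Similarly, the valuation centred on the
$y$-axis with weights $(1,b)$ in $(x,u)$ has log discrepancy $b+1$, and its value on
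$\Delta$ is $b(1+\frac1a)>b+1$. So $\J(\Delta)$ vanishes on both axes, whose union
has ideal $(u,xy)$.

For the membership, notice that the measure
\[
\frac{|u|^{2(1-\frac1a-\eta)}\;|dx\wedge dy\wedge du|^2}
{|u-x^b|^{2(1-\eta)}\;|u-y^a|^{2(1-\eta)}}
\]
is locally finite on $\C^3\setminus\{o\}$. The action of $\lambda\in\C^*$ with
weights $(a,b,ab)$ multiplies it by $|\lambda|^{2(a+ab\eta)}$. The exponent is
positive, so the measure is finite near $o$ as well. This proves \eqref{eq:ideal}.

\smallskip\noindent\emph{The global sections.}
Since $B_1$ and $B_2$ are smooth at the points blown up, the divisor
$K_X+B_1+B_2$ is the pull-back of $K_{X_0}+B_1+B_2$. Therefore
$(K_X+F+mL)|_\Gamma\cong\OO_\Gamma(e\cdot\infty)$, where
\[
e=-(1+a+b+ab)+2ab+(b+1)+1+m=ab-1\;.
\]
So, in a suitable frame near $o$, every global section $f$ of $K_X+F+mL$ restricts
on $\Gamma$ to a polynomial in $\tau$ of degree less than $ab$.

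Suppose that $f$ lies in $\J(\Delta)$. By \eqref{eq:ideal}, one can write
$f=\lambda u+g$ with $\lambda\in\C$ and $g\in u\,\m_o+(xy)$. The equation
$ia+jb=ab$ has no solution with $i,j\geq1$, so $g|_\Gamma$ has no term in
$\tau^{ab}$. Thus $\lambda$ is the coefficient of $\tau^{ab}$ in $f|_\Gamma$, and it
vanishes.

Consequently, all global sections of $(K_X+F+mL)\otimes\I(\varphi)$ vanish to order
at least $2$ at $o$, although $u\in\I(\varphi)_o$. The $1$-jets are not generated at
$o$.

For $n>3$, take $X\times\PP^{n-3}$ with the polarisation $L\boxtimes\OO(1)$ and the
pull-backs of $F$ and $\varphi$. By the K\"unneth formula, the same failure occurs
along $\{o\}\times\PP^{n-3}$.
\end{example}

\begin{remark}
In the example, put $D=\eta(B_1+B_2)$, $H=mL$ and $N=F+mL$. Then
$\J(\Delta+D)\subset\m_o^2$, and the nefness assumptions of Theorem
\ref{thm:extension} hold. So the Seshadri condition in that theorem cannot be
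replaced by lower bounds on the degrees $H^{\dim Z}\cdot Z$ of all subvarieties
$Z$, even for $s=1$. Such bounds are all that is needed at the first jumping number
in \cite{AS}.

The example does not contradict Conjecture \ref{conj:Fujita}, since $\I(\varphi)$
is non-trivial at $o$. On a threefold, the proof of Theorem \ref{thm:Fujita} with
$m_1=86$ locates any failure of very ampleness. If $m\geq90$ and $K_X+mL$ does not
separate tangent vectors at $x$, then $x$ lies on one of the finitely many curves
$C\subset\Sigma$, and this curve satisfies
\[
\mult_xC\geq\tfrac14(m-86)\,L\cdot C\;.
\]
A uniform very ampleness bound for threefolds is thereby reduced to the study of
such highly singular points.
\end{remark}

\end{document}
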